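\documentclass[12pt,reqno]{amsart}
\usepackage{geometry,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{cj}[thm]{Conjecture}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\cH}{\mathcal H}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cG}{\mathcal G}
\newcommand{\cT}{\mathcal T_{\mathrm{mult}}}
\newcommand{\fm}{\mathfrak m}
\newcommand{\eps}{\varepsilon}
\newcommand{\sing}{\operatorname{sing}^+\!}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\Id}{\mathrm{Id}}

\begin{document}

\title[Generic Flows Have No Mass Drop]{No Mass Drop and Partial Regularity for Generic Mean Curvature Flow}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Payne showed that a Brakke flow has no mass drop precisely when the multiplicity one conjecture holds $\cH^n$-a.e.\ at each time. We prove that both statements are true for generic initial data, in every dimension and for all time. For almost every leaf of a foliation by closed hypersurfaces in $\R^{n+1}$, the singular set of the level set flow has parabolic Hausdorff dimension at most $n-\beta$, where $\beta>0$ depends only on $n$, and the Brakke inequality is an equality. Nothing is assumed about multiplicity, the type of the singularities, or the number of singular times. This settles three conjectures of Ilmanen for generic flows. The main tool is an integral estimate comparing the inscribed and outer radii with a positive Jacobi field.
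\end{abstract}
\maketitle

\section{Introduction}

A closed hypersurface in $\R^{n+1}$ moving by mean curvature becomes singular in finite time. To use the flow in geometry one must continue it as a weak solution. One then needs to know that the singular set is small and that no area is lost there.

The two standard weak solutions are level set flow \cite{CGG,ES1} and Brakke flow \cite{Bra}. They are linked by work of Evans--Spruck \cite{ES4} and Ilmanen \cite{Ilm94}: a generic level set flow carries a unit density Brakke flow. Ilmanen proved that this flow is smooth $\cH^n$-a.e.\ at almost every time, and Laux--Ullrich \cite{LU} proved that it is a BV solution satisfying the energy dissipation inequality. These results allow a whole region to become singular and disappear at one instant. Metzger--Schulze \cite{MS} excluded this for mean convex flows, using White's regularity theory \cite{Wh00}. Payne \cite{Pay} then showed that the absence of mass drop is equivalent to an almost everywhere form of the multiplicity one conjecture. He deduced that a generic flow has no mass drop \emph{until} a higher multiplicity plane appears as a tangent flow.

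Our main result removes this condition (Theorem \ref{thm:main}). In every dimension, a generic flow satisfies all of the equivalent statements in Payne's theorem for all time, and each holds in a stronger form. The singular set has parabolic codimension more than two in the spacetime track, and the mass obeys the same integral identity as for a smooth flow.

For surfaces in $\R^3$, Bamler--Kleiner \cite{BK} have proved the multiplicity one conjecture, and they bound the dimension of the singular set of any nonfattening flow by one. Their proof uses the genus. In higher dimensions, the regularity theory for generic flows begun in \cite{CCMS} has so far required an entropy bound or a multiplicity one hypothesis; see the introduction of \cite{DHS} for a recent account. To our knowledge, Theorem \ref{thm:main} is new for every $n\ge3$.

\subsection{Definitions and Conjectures}

A \textbf{foliated family} is a family of closed hypersurfaces $M^s=\{h=s\}$, $s\in(-1,1)$, where $h:\R^{n+1}\to\R$ is smooth, $\{h\ge-2\}$ is compact, and $Dh\neq0$ on $\{|h|\le2\}$. Every smooth closed embedded connected hypersurface is the leaf $M^0$ of such a family, for instance the family of its nearby parallel hypersurfaces. As in \cite{Ilm94,Pay}, a property is \textbf{generic} if it holds for almost every leaf of every foliated family.

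We write $F_t(M)$ for the level set flow of $M$. If it is nonfattening, $\mu_t$ denotes the associated unit density Brakke flow (Theorem \ref{thm:ilmanen}), and $\sing\mu$ is the set of points of the spacetime support which are not fully smooth (Section \ref{sec:sing}). Set
\[
\cB(\mu_t,\phi)=\int -\phi|\vec H|^2+D\phi\cdot\vec H\,d\mu_t .
\]
We use $\cH^a_P$ for Hausdorff measure with respect to the parabolic distance $d_P((x,t),(x',t'))=\max\{|x-x'|,|t-t'|^{1/2}\}$. The track of a smooth flow has parabolic dimension $n+2$.

The following conjectures concern the nonfattening flow of a smooth closed hypersurface. The first three are Ilmanen's \cite[Appendix]{Ilm94}, and the fourth is suggested by \cite{MS}. We follow the formulations in \cite{Pay}.

\begin{cj}[Better Partial Regularity]\label{cj:A}
The singular set has zero $n$-dimensional Euclidean Hausdorff measure in spacetime.
\end{cj}

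\begin{cj}[No Mass Drop]\label{cj:B}
The total mass of $\mu_t$ is a continuous function of $t$.
\end{cj}

\begin{cj}[Equality in Brakke's Inequality]\label{cj:C}
For a.e.\ $t$, the upper derivative of $\mu_t(\phi)$ equals $\cB(\mu_t,\phi)$ for all $\phi\in C^2_c(\R^{n+1},\R_{\ge0})$.
\end{cj}

\begin{cj}[Integral Brakke Equality]\label{cj:D}
For all $0\le t_1\le t_2$ and all $\phi\in C^2_c(\R^{n+1},\R_{\ge0})$,
\begin{equation}\label{eq:equality}
\mu_{t_2}(\phi)-\mu_{t_1}(\phi)=\int_{t_1}^{t_2}\cB(\mu_t,\phi)\,dt .
\end{equation}
\end{cj}

\subsection{Statements of Results}

Let $\cT(t)$ be the set of $x$ such that some tangent flow at $(x,t)$ is a plane of multiplicity at least two. The main theorem of \cite{Pay} says that, for a unit density, unit regular integral Brakke flow with bounded area ratios, the following are equivalent on a time interval $(0,T)$:
\begin{enumerate}
\item[(P1)] $\cH^n(\cT(t))=0$ for every $t$;
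\item[(P2)] $\cH^n((\sing\mu)_t)=0$ for every $t$;
\item[(P3)] $t\mapsto\mu_t(\phi)$ is continuous for every $\phi$.
\end{enumerate}
That theorem does not decide whether the conditions hold. We prove that they do generically, and we strengthen each of them.

\begin{thm}\label{thm:main}
For each $n\ge1$ there is $\beta=\beta(n)\in(0,1)$ with the following property. Let $\{M^s\}$ be a foliated family in $\R^{n+1}$. For almost every $s$, the level set flow of $M^s$ is nonfattening, its Brakke flow is $\mu_t=\cH^n\lfloor F_t(M^s)$ for every $t\ge0$, and:
\begin{enumerate}
\item $\cH^{n-\beta}_P\big(\bigcup_{t>0}\cT(t)\times\{t\}\big)<\infty$;
\item $\cH^{n-\beta}_P(\sing\mu)<\infty$;
\item the equality \eqref{eq:equality} holds for all $0\le t_1\le t_2$ and all $\phi\in C^2_c(\R^{n+1},\R_{\ge0})$.
\end{enumerate}
\end{thm}

In \cite{Pay}, conclusion (3) is obtained when there are no higher multiplicity planar tangent flows and only countably many singular times. Neither hypothesis is needed here.

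\begin{cor}\label{cor:conj}
In every dimension, a generic flow satisfies Conjectures \ref{cj:A}--\ref{cj:D}, and it satisfies (P1)--(P3) for all time. Moreover, for a.e.\ $t$ the slice $(\sing\mu)_t$ is empty if $n\le2$ and has finite $\cH^{n-2-\beta}$ measure if $n\ge3$.
\end{cor}

\begin{rmk}
A strictly mean convex flow foliates a collar for a short time, and the flows of the leaves are time translates of each other. So Theorem \ref{thm:main} applies to \emph{every} such flow. This recovers the equality of Metzger--Schulze without using \cite{Wh00}. Mean convex tori which collapse onto an $(n-1)$-sphere show that the theorem would be false for $\beta>1$.
\end{rmk}

\begin{rmk}
We do not prove the full multiplicity one conjecture, since higher multiplicity might still occur on the small set in (1). We say nothing about the exceptional leaves, and we have not tried to optimize $\beta$.
\end{rmk}

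\subsection{Method of Proof}

If all level sets of $u$ move by mean curvature, then $w=1/|Du|$ is formally a positive Jacobi field on each of them. We work on the smooth graphical flows of Evans--Spruck, where this is rigorous. Let $\kappa$ be the sum of the reciprocals of the inscribed and outer radii. The maximum principle of Andrews \cite{And} and Andrews--Langford--McCoy \cite{ALM} gives $\kappa\le Cw$, so $w$ is large near every singularity, including one with higher multiplicity. The related bound $|A|\le Cw$ is used by Colding--Minicozzi \cite{CM} to study the Hessian of $u$ up to the first singular time in $\R^3$.

The main new estimate is that, for a dimensional constant $\delta>0$,
\[
\iint\kappa^2|A|^2w^{\delta-2}\le C
\]
(Theorem \ref{thm:monotone}). As in Huisken's pinching estimates \cite{Hui84}, the gain $\delta$ produces a bad reaction term which must be absorbed. Where $|A|$ is comparable to $\kappa$, Simons' identity does this. Where $|A|$ is much smaller than $\kappa$, one should picture two nearby sheets, and that identity is not enough. There we prove a variant of Brendle's inequality for the inscribed radius \cite{Bre}, in which the Laplacian is perturbed by a multiple of $A$ (Proposition \ref{prop:twopoint}). The freedom to weight the second derivatives of a two-point function was used for other purposes in \cite{AL,Bre}. That nearby sheets satisfy a better inequality is also central to \cite{BK}.

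Evans--Spruck \cite{ES4} found an $L^1$ bound for $H$ which, in these terms, controls $\int|H|w$. Interpolating the two bounds controls $\iint w^\beta H^2$, and then $\iint w^\beta(|A|^2+|\nabla\log w|^2)$. By Huisken's monotonicity formula, this last integral concentrates with $(n-\beta)$-dimensional density at each singular point. A covering argument bounds the singular set, and a set so small cannot absorb any mass.

\subsection{Outline of the Paper}

Section \ref{sec:prelim} collects the known results that we use. In Section \ref{sec:estimates} we prove the curvature estimates for the regularized flows. In Section \ref{sec:regularity} we bound the singular set and prove Theorem \ref{thm:main} and Corollary \ref{cor:conj}.

\section{Preliminaries}\label{sec:prelim}

We write $D$ for the Euclidean derivative and $\nabla$ for the covariant derivative on a hypersurface. $P_r(X)$ is the $d_P$-ball of radius $r$ about a spacetime point $X$.

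\subsection{Brakke Flow}

Let $\{\mu_t\}_{t\ge0}$ be an integral $n$-dimensional Brakke flow with bounded area ratios, so that $\mu_t(B_r(x))\le\Lambda r^n$. We need three standard facts \cite{Bra}, \cite[\S\S6--7]{Ilm94}. First, $|\vec H|^2$ is locally integrable with respect to $d\mu_t\,dt$. Second, for nonnegative $\phi(x,t)$ in $C^2_c$ with support in $\{t>0\}$,
\begin{equation}\label{eq:defect}
\cD(\phi):=\iint\partial_t\phi+D\phi\cdot\vec H-\phi|\vec H|^2\,d\mu_t\,dt\ \ge0 .
\end{equation}
Third, for $t>0$ and nonnegative $\phi(x)$ in $C^2_c$, the one-sided limits below exist and
\begin{equation}\label{eq:sandwich}
\lim_{t'\nearrow t}\mu_{t'}(\phi)\ge\mu_t(\phi)\ge\lim_{t'\searrow t}\mu_{t'}(\phi).
\end{equation}

\subsection{Level Set Flow}

Fix a foliated family, with defining function $h$. Choose a smooth nondecreasing $\zeta:\R\to\R$ which is the identity on $[-1,1]$ and is constant on $(-\infty,-2]$ and on $[2,\infty)$. We require that $\zeta'$ be monotone on each side of $0$. Let $u$ be the viscosity solution of
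\[
u_t=|Du|\dv(Du/|Du|),\qquad u(\cdot,0)=g:=\zeta\circ h .
\]
For $|s|<1$ we have $F_t(M^s)=\{u(\cdot,t)=s\}$. We denote its spacetime track by $Z^s$. It agrees with the classical flow of $M^s$ for a short time \cite{ES1}.

Fix $R$ with $\{h\ge-2\}\subset B_R$, and put $T=R^2/n$. By comparison with a shrinking sphere, $u$ is constant outside $B_R\times[0,T/2]$, and $Z^s$ is contained in this cylinder.

\begin{thm}[{\cite[11.4]{Ilm94}}]\label{thm:ilmanen}
If $\cH^{n+1}(F_t(M^s))=0$ for all $t$, then the measures $\mu_t=\cH^n\lfloor\partial^*\{u(\cdot,t)>s\}$ form a unit density integral Brakke flow.
\end{thm}

Since $M^s$ is smooth, this flow has bounded area ratios by the monotonicity formula.

\subsection{Singularities and Convergence}\label{sec:sing}

A point of the spacetime support of $\mu$ is \textbf{fully smooth} if, in a neighborhood extending both forward and backward in time, $\mu_t$ is the area measure of a smooth properly embedded flow. The remaining points with $t>0$ make up $\sing\mu$.

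A point of $Z^s$ is \textbf{regular} if near it $Z^s$ is the track of a smooth properly embedded mean curvature flow and $u-s$ has opposite signs on the two sides. Let $S^s$ be the set of points of $Z^s$ with $t>0$ which are not regular.

For hypersurfaces in $\R^{N+1}$, put $\rho_{p,\tau}(q)=(4\pi\tau)^{-N/2}e^{-|p-q|^2/4\tau}$. On a smooth flow $\Gamma_t$, let $\partial_t$ be the derivative along normal trajectories and let $\Box=\partial_t-\Delta$. Huisken's monotonicity formula \cite{Hui90,EH} gives, for $f\ge0$ and $t<t_0$,
\begin{equation}\label{eq:huisken}
\frac{d}{dt}\int_{\Gamma_t}f\rho_{p,t_0-t}\,d\cH^N\le\int_{\Gamma_t}(\Box f)\,\rho_{p,t_0-t}\,d\cH^N .
\end{equation}
We apply it only to smooth periodic graphs and periodic $f$, for which there is no difficulty at infinity. We use White's local regularity theorem in the following form.

\begin{thm}[\cite{Wh05}]\label{thm:white}
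There is $\eps_*=\eps_*(N)>0$ with the following property. Let $\Gamma^j_t$ be smooth properly embedded mean curvature flows of hypersurfaces in $\R^{N+1}$, let $U$ be open in spacetime, and let $\tau_0>0$. Suppose that $\int_{\Gamma^j_{t-\tau}}\rho_{p,\tau}\,d\cH^N\le1+\eps_*$ for all $j$, all $(p,t)\in U$ and all $\tau\in(0,\tau_0]$. Then a subsequence converges smoothly, with multiplicity one, on compact subsets of $U$ to a smooth properly embedded mean curvature flow in $U$.
\end{thm}

\subsection{Parabolic Regularization}

To avoid terms at infinity, we extend $g$ and $u$ periodically from the cube $Q=[-2R,2R]^{n+1}$. The extension of $u$ is again a viscosity solution, because $u$ is constant near $\partial Q$. For $\eps\in(0,1)$, let $u_\eps$ be the periodic solution of
\[
(u_\eps)_t=W\dv(Du_\eps/W),\qquad W=\sqrt{|Du_\eps|^2+\eps^2},\qquad u_\eps(\cdot,0)=g .
\]
It is smooth for all $t\ge0$, and $u_\eps\to u$ uniformly on $\R^{n+1}\times[0,T]$ as $\eps\to0$. See \cite[\S4]{ES1}, and \cite{Ilm92} for level set flow on a compact manifold.

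From now on $N=n+1$. The graphs
\[
\Gamma^\eps_t=\{(x,u_\eps(x,t)/\eps)\}\subset\R^{N+1}
\]
move by mean curvature, with unit normal $\nu=(-Du_\eps,\eps)/W$. Our convention is $A=D\nu$ and $H=\operatorname{tr}A$, so that the velocity is $-H\nu$ and $H=-\dv(Du_\eps/W)$. Define
\[
w=\frac1W=\frac{\langle\nu,e_{N+1}\rangle}{\eps},\qquad Y=\nabla\log w .
\]
Viewing $A$ as an endomorphism, we have the standard identities \cite{Hui84,EH}
\begin{gather}
\partial_t\nu=\nabla H,\quad \Box A=|A|^2A,\quad\Box|A|^2=2|A|^4-2|\nabla A|^2,\quad\Box w=|A|^2w,\notag\\
\Delta A=\nabla^2H+HA^2-|A|^2A.\label{eq:simons}
\end{gather}
In particular, for $a\in\R$,
\begin{equation}\label{eq:powers}
\Box w^a=a\,w^a\big(|A|^2+(1-a)|Y|^2\big).
\end{equation}

For a periodic function $f$ on $\Gamma^\eps_t$, an integral with no domain indicated means
\[
\int f:=\eps\int_{\Gamma^\eps_t\cap(Q\times\R)}f\,d\cH^N=\int_Qf\,W\,dx .
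\]
This is an integral over a closed manifold. So we may integrate by parts, and $\frac{d}{dt}\int f=\int(\partial_tf-H^2f)$. The letters $c,C$ denote positive constants which may depend on $n,h,\zeta,R$ but never on $\eps$, while $C_N$ depends only on the dimension.

The next lemma is due to Evans--Spruck \cite{ES4}. We include the proof for our periodic setting.

\begin{lem}\label{lem:ES}
For all $t\ge0$ we have $w\ge c$ and $\int|H|w\le C$. Also, $\int w^a\le C$ for $a\in[0,1]$.
\end{lem}

\begin{proof}
The minimum of $w$ is nondecreasing because $\Box w\ge0$. So $W\le C$, and $\int w^a=\int_QW^{1-a}dx\le C$.

Let $v=(u_\eps)_t=-WH$. Differentiating at fixed $x$ gives $-H_t=\dv(\mathbf b\,Dv)$, where $\mathbf b=W^{-1}(\Id-W^{-2}Du_\eps\otimes Du_\eps)$ is positive definite. Approximating the sign function by smooth increasing odd functions, we get for a.e.\ $t$
\[
\frac{d}{dt}\int_Q|H|\,dx=\int_Q\operatorname{sign}(v)\dv(\mathbf b\,Dv)\,dx\le0 .
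\]
At $t=0$, $H$ vanishes outside $\{|h|\le2\}$. On that set $|Dh|\ge c$, and $|H|\le C+C\eps^2|\zeta''|(c^2\zeta'^2+\eps^2)^{-3/2}$, where $\zeta',\zeta''$ are evaluated at $h$. By the coarea formula and the piecewise monotonicity of $\zeta'$,
\[
\int|H|w=\int_Q|H|\,dx\le C+C\int_0^\infty\frac{\eps^2\,dy}{(c^2y^2+\eps^2)^{3/2}}\le C.\qedhere
\]
\end{proof}

\section{Noncollapsing and Curvature Estimates}\label{sec:estimates}

In this section $\eps$ is fixed, $\Gamma_t=\Gamma^\eps_t$, and $t\in[0,T]$.

\subsection{The Inscribed and Outer Curvatures}

For distinct $p,q\in\Gamma_t$, define
\[
k(p,q)=\frac{2\langle p-q,\nu(p)\rangle}{|p-q|^2},\qquad\kappa_\pm(p)=\max\Big\{1,\ \sup_{q\ne p}\pm k(p,q)\Big\},\qquad\kappa=\kappa_++\kappa_- .
\]
The principal curvatures $\lambda_1\le\dots\le\lambda_N$ lie in $[-\kappa_-,\kappa_+]$. Hence $|A|^2\le N\kappa^2$ and $0\le\kappa_+-\lambda_i\le\kappa$.

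\begin{lem}\label{lem:semiconvex}
The functions $\kappa_\pm$ are periodic, Lipschitz and semiconvex in $(x,t)$, with constants depending on $\eps$. If $\kappa_+(p)>\max\{1,\lambda_N\}$, then $\kappa_+(p)=k(p,q)$ for some $q\neq p$. At $t=0$ we have $\kappa_\pm\le Cw$.
\end{lem}

\begin{proof}
Let $p$ lie over $x$ and $q$ over $x+\ell\omega$, where $|\omega|=1$. By Taylor's formula,
\[
k(p,q)=\frac{-2w(x)\int_0^1(1-\sigma)\,D^2u_\eps(x+\sigma\ell\omega)(\omega,\omega)\,d\sigma}{1+\eps^{-2}\big(\int_0^1Du_\eps(x+\sigma\ell\omega)\cdot\omega\,d\sigma\big)^2}.
\]
This is smooth in $(x,t,\ell,\omega)$, including at $\ell=0$, where it is a normal curvature. Since $|k|\le2/\ell$, only $\ell\in[0,2]$ matters. So $\kappa_\pm$ is the maximum of a compact family of smooth functions, which gives the first two claims. At $t=0$ the formula gives $|k|\le\|D^2g\|_\infty w$, and $w\ge c$.
\end{proof}

For $\eta\in[0,1]$, put
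\[
\gamma_\pm=\eta\,\kappa^{-2}(\kappa_\pm-2|A|)_+,\qquad a_\pm=(\Id\pm\gamma_\pm A)^2 .
\]
Note that
\begin{equation}\label{eq:gamma}
\gamma_\pm\le\eta/\kappa,\qquad\gamma_\pm\kappa_\pm\le\eta,\qquad\gamma_\pm|A|\le\eta/2 .
\end{equation}
When $\eta=0$, the next proposition is essentially Brendle's inequality \cite{Bre}, and we follow his computation. What is new is the second term on the right side.

\begin{prop}\label{prop:twopoint}
Let $\bar t>0$. Suppose that $\Phi$ is smooth, that $\Phi\ge\kappa_\pm$ near $(p,\bar t)$ for $t\le\bar t$, and that equality holds at $(p,\bar t)$. Then, at $(p,\bar t)$,
\begin{equation}\label{eq:twopoint}
\begin{split}
\partial_t\Phi-a_\pm^{ij}\nabla_i\nabla_j\Phi\le{}&|A|^2\kappa_\pm-\frac12\gamma_\pm\kappa_\pm^2|A|^2-\frac2\kappa|\nabla\Phi|^2\\
&+\frac{C_N\eta}{\kappa}\big(|\nabla\Phi|^2+|\nabla A|^2\big).
\end{split}
\end{equation}
\end{prop}

\begin{proof}
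Reversing $\nu$ exchanges the two signs, so we treat $\kappa_+$ and write $\gamma=\gamma_+$. Take normal coordinates at $p$ along principal directions $e_i$. Put $\Phi_i=\nabla_i\Phi$, $\Phi_{ii}=\nabla_i\nabla_i\Phi$ and $b_i=\Phi-\lambda_i\in[0,\kappa]$.

\smallskip\noindent\textbf{Case 1: $\kappa_+=1$.}
Here $\Phi$ has a minimum, so $\nabla\Phi=0$ and the left side of \eqref{eq:twopoint} is nonpositive. The right side is nonnegative by \eqref{eq:gamma}.

\smallskip\noindent\textbf{Case 2: $\kappa_+=\lambda_N>1$.}
Here $\gamma=0$. The endomorphism $B=\Phi\,\Id-A$ is nonnegative near $(p,\bar t)$ for $t\le\bar t$. If $b_j=0$, the first derivative test for $\langle Be_j,e_j\rangle$ gives $\Phi_i=\nabla_iA_{jj}$ for all $i$. Along the unit speed geodesic $q(\sigma)$ from $p$ in the direction $e_j$,
\[
k(p,q(\sigma))=\lambda_j+\tfrac13\sigma\nabla_jA_{jj}+O(\sigma^2).
\]
This is at most $\kappa_+=\lambda_j$, so $\nabla_jA_{jj}=0$. Thus $\Phi_j=0$ whenever $b_j=0$.

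Extend $e_N$ to a vector field $\xi$ such that, at the point, $\nabla_j\xi=0$ for $j<N$ and $\nabla_N\xi=\sum_{b_i>0}(\Phi_i/b_i)e_i$. For $b_i>0$, the Codazzi equation gives $\langle(\nabla_NB)e_N,e_i\rangle=-\nabla_iA_{NN}=-\Phi_i$. The function $\langle B\xi,\xi\rangle$ has a minimum at the point, and $Be_N=0$ there. Therefore
\[
0\ge\Box\langle B\xi,\xi\rangle=\Box\Phi-|A|^2\lambda_N+2\sum_{b_i>0}\frac{\Phi_i^2}{b_i}\ge\Box\Phi-|A|^2\kappa_++\frac2\kappa|\nabla\Phi|^2 .
\]

\smallskip\noindent\textbf{Case 3: $\kappa_+>\max\{1,\lambda_N\}$.}
Now every $b_i$ is positive. By Lemma \ref{lem:semiconvex}, the function
\[
F=\tfrac12\Phi(p)|p-q|^2-\langle p-q,\nu(p)\rangle
\]
vanishes at some $(p,q,\bar t)$ with $q\ne p$, and it is nonnegative nearby for $t\le\bar t$. Put $d=|p-q|$ and $z_i=\langle p-q,e_i\rangle$. The conditions $F=0$ and $\partial_iF=0$ say that
\[
\langle p-q,\nu\rangle=\frac{d^2}2\Phi,\qquad z_i=-\frac{d^2}{2}\frac{\Phi_i}{b_i}.
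\]
Summing the squares gives
\begin{equation}\label{eq:d}
\frac2{d^2}=\frac12\Big(\Phi^2+\sum_j\frac{\Phi_j^2}{b_j^2}\Big).
\end{equation}
The first derivative test in $q$ says that $\nu'=\nu-\Phi\,(p-q)$ is normal to $\Gamma_{\bar t}$ at $q$. This vector is the reflection of $\nu$ across $(p-q)^\perp$. So the reflections $e_i'=e_i-2z_i(p-q)/d^2$ form an orthonormal tangent basis at $q$. Let $\partial_i'$ denote derivatives in the corresponding normal coordinates, and write the mean curvature vector at $q$ as $-H'\nu'$. Using the Codazzi equation and the formula for $z_i$, we compute
\begin{align*}
\partial_i\partial_iF&=b_i+\frac{d^2}2E_i,\qquad E_i:=\Phi_{ii}-\frac{2\Phi_i^2}{b_i}-\Phi\lambda_ib_i+\sum_j\nabla_jA_{ii}\frac{\Phi_j}{b_j},\\
\partial_i\partial_i'F&=\Phi_iz_i-b_i\Big(1-\frac{2z_i^2}{d^2}\Big)=-b_i,\\
\sum_i\partial_i'\partial_i'F&=N\Phi-H',\\
\partial_tF&=\frac{d^2}2\Big(\partial_t\Phi-\Phi^2H+\sum_j\nabla_jH\frac{\Phi_j}{b_j}\Big)+H-H'.
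\end{align*}
Let $\sigma_i=\gamma\lambda_i$. We evaluate the spatial Hessian of $F$ on the vectors $((1+\sigma_i)e_i,e_i')$ and sum over $i$. This yields
\[
\partial_tF\le0\le\frac{d^2}2\sum_i(1+\sigma_i)^2E_i+\sum_i\sigma_i^2b_i+H-H'.
\]
The terms $H-H'$ cancel. By \eqref{eq:d} and the identity $\Phi^2H-\Phi\sum_i\lambda_ib_i=|A|^2\Phi$,
\begin{align*}
\partial_t\Phi-a_+^{ij}\nabla_i\nabla_j\Phi\le{}&|A|^2\Phi-2\sum_i(1+\sigma_i)^2\frac{\Phi_i^2}{b_i}-\gamma\Phi\sum_i\lambda_i^2b_i\Big(2+\sigma_i-\frac{\gamma\Phi}2\Big)\\
&+\sum_{i,j}\sigma_i(2+\sigma_i)\nabla_jA_{ii}\frac{\Phi_j}{b_j}+\frac12\sum_{i,j}\sigma_i^2b_i\frac{\Phi_j^2}{b_j^2}.
\end{align*}
Since $|\sigma_i|\le\eta/2$ and $b_i\le\kappa$, the second term on the right is at most $-2(1-\eta)|\nabla\Phi|^2/\kappa$. If $\gamma=0$, the remaining terms vanish and we are done. If $\gamma>0$, then $|A|<\Phi/2$, so $\Phi/2\le b_i\le3\Phi/2$ and $|\sigma_i|\le\gamma\Phi/2\le1/2$. The third term is then at most $-\frac12\gamma\Phi^2|A|^2$. The last two are together at most $C_N\gamma(|\nabla A||\nabla\Phi|+|\nabla\Phi|^2)$. As $\gamma\le\eta/\kappa$, this proves \eqref{eq:twopoint}.
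\end{proof}

The first consequence is Andrews' noncollapsing estimate, with $w$ in place of the mean curvature (cf.\ \cite{ALM}).

\begin{cor}\label{cor:noncollapsing}
$\kappa\le Cw$ for $0\le t\le T$.
\end{cor}

\begin{proof}
By Lemma \ref{lem:semiconvex}, $\kappa_\pm<Kw$ at $t=0$ for some $K$ independent of $\eps$. For $\sigma>0$, the function $\Phi=(K+\sigma t)w$ satisfies $\Box\Phi>|A|^2\Phi$. By Proposition \ref{prop:twopoint} with $\eta=0$, there is no first time at which $\kappa_\pm$ touches $\Phi$. Let $\sigma\to0$.
\end{proof}

Next we put \eqref{eq:twopoint} in weak form. Let
\[
G=|\nabla\kappa_+|^2+|\nabla\kappa_-|^2,\qquad E=\{|A|\le\kappa/8\}.
\]

\begin{lem}\label{lem:weak}
For a.e.\ $t$ and every nonnegative periodic Lipschitz function $\phi$ on $\Gamma_t$,
\begin{align*}
\int\phi\,\partial_t\kappa\le{}&-\int\langle\nabla\phi,\nabla\kappa\rangle+\int\phi\Big(|A|^2\kappa-\frac{2G}\kappa-\frac\eta{32}\mathbf 1_E\,\kappa|A|^2\Big)\\
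&+C_N\eta\int\Big(|\nabla\phi|\,G^{1/2}+\phi\,\frac{G+|\nabla A|^2}\kappa\Big).
\end{align*}
\end{lem}

\begin{proof}
By Lemma \ref{lem:semiconvex} and Alexandrov's theorem, $\kappa_\pm$ has a second order expansion at almost every point of spacetime. Apply Proposition \ref{prop:twopoint} to the Taylor polynomial plus a small positive quadratic, and let the quadratic tend to zero. We find that \eqref{eq:twopoint} holds a.e.\ with $\Phi=\kappa_\pm$ and with pointwise derivatives.

The distributional Hessian of a semiconvex function dominates its pointwise Hessian \cite[Ch.~6]{EG}. Since $\phi\,a_\pm$ is Lipschitz and nonnegative definite,
\[
\int\phi\,a_\pm^{ij}\nabla_i\nabla_j\kappa_\pm\le-\int\nabla_i(\phi\,a_\pm^{ij})\nabla_j\kappa_\pm .
\]
By \eqref{eq:gamma} and the definition of $\gamma_\pm$, we have almost everywhere
\[
|a_\pm-\Id|\le C_N\eta,\qquad|\nabla a_\pm|\le C_N\eta\,\kappa^{-1}\big(G^{1/2}+|\nabla A|\big).
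\]
Finally, on $E$ the larger of $\kappa_\pm$ is at least $\kappa/2$. For that choice of sign, $\gamma_\pm\ge\eta/(4\kappa)$ and so $\frac12\gamma_\pm\kappa_\pm^2\ge\eta\kappa/32$. Adding the inequalities for the two signs proves the lemma.
\end{proof}

\subsection{Integral Estimates}

\begin{thm}\label{thm:monotone}
There is $\delta=\delta(n)\in(0,1)$ such that
\[
\int_0^T\!\!\int\kappa^2|A|^2w^{\delta-2}\,dt\le C .
\]
\end{thm}

\begin{proof}
For now let $\delta\in(0,1)$ be arbitrary. Put $\alpha=2-\delta\in(1,2)$ and $\psi=w^{-\alpha}$. The constants $C_N$ below do not depend on $\delta$ or $\eta$. By \eqref{eq:powers},
\[
\nabla\psi=-\alpha\psi Y,\qquad\Box\psi=-\alpha\psi\big(|A|^2+(\alpha+1)|Y|^2\big).
\]

\smallskip\noindent\textbf{The evolution of $\kappa^2\psi$.}
The function $\int\kappa^2\psi$ is Lipschitz in $t$. For a.e.\ $t$ its derivative is
\[
\int\Big(2\kappa\psi\,\partial_t\kappa+\kappa^2\Box\psi-2\kappa\langle\nabla\kappa,\nabla\psi\rangle-H^2\kappa^2\psi\Big).
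\]
We apply Lemma \ref{lem:weak} with $\phi=2\kappa\psi$, noting that $|\nabla\phi|\le C_N\psi(G^{1/2}+\kappa|Y|)$. This gives
\begin{align*}
\frac d{dt}\int\kappa^2\psi\le\int\psi\Big[&\delta\kappa^2|A|^2-\frac\eta{16}\mathbf 1_E\,\kappa^2|A|^2-\kappa^2H^2+C_N\eta\big(G+|\nabla A|^2+\kappa^2|Y|^2\big)\\
&-4G-2|\nabla\kappa|^2+4\alpha\kappa\langle Y,\nabla\kappa\rangle-\alpha(\alpha+1)\kappa^2|Y|^2\Big].
\end{align*}
Since $|\nabla\kappa|^2\le2G$, the second line is at most
\[
-G-\tfrac72|\nabla\kappa|^2+4\alpha\kappa|Y||\nabla\kappa|-\alpha(\alpha+1)\kappa^2|Y|^2\le-G-\alpha\big(1-\tfrac\alpha7\big)\kappa^2|Y|^2,
\]
and $\alpha(1-\alpha/7)\ge1/2$.

\smallskip\noindent\textbf{The evolution of $|A|^2\psi$.}
Similarly,
\begin{align*}
\frac d{dt}\int|A|^2\psi&=\int\psi\Big[\delta|A|^4-2|\nabla A|^2+2\alpha\langle Y,\nabla|A|^2\rangle-\alpha(\alpha+1)|A|^2|Y|^2-H^2|A|^2\Big]\\
&\le\int\psi\Big[\delta|A|^4-|\nabla A|^2+16|A|^2|Y|^2\Big].
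\end{align*}
Let $\theta=1/(64N)$, and define
\[
I=\int(\kappa^2+\theta|A|^2)\psi,\qquad J=\int\psi\big(|\nabla A|^2+\kappa^2|Y|^2+\kappa^2H^2\big).
\]
Fix $\eta=\eta(N)\in(0,1]$ so that the coefficient $C_N\eta$ above is at most $\theta/2$. Adding the two estimates and using $|A|^2\le N\kappa^2$, we obtain
\begin{equation}\label{eq:Iprime}
I'\le2\delta\int\psi\kappa^2|A|^2-\frac\eta{16}\int\mathbf 1_E\,\psi\kappa^2|A|^2-\frac\theta2J .
\end{equation}

\smallskip\noindent\textbf{The complement of $E$.}
Take the inner product of \eqref{eq:simons} with $\psi A$ and integrate by parts:
\[
\int\psi|A|^4=\int\psi\big(|\nabla A|^2-|\nabla H|^2+H\operatorname{tr}A^3\big)+\int\nabla_l\psi\,\big(A_{ij}\nabla_lA_{ij}-A_{lj}\nabla_jH\big).
\]
Since $H\operatorname{tr}A^3\le\frac12|A|^4+\frac12H^2|A|^2$, this gives $\int\psi|A|^4\le C_NJ$. Outside $E$ we have $\kappa^2\le64|A|^2$, so
\[
\int(1-\mathbf 1_E)\,\psi\kappa^2|A|^2\le C_NJ .
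\]
Together with \eqref{eq:Iprime}, this provides $c_0=c_0(N)\in(0,1)$ such that
\[
I'\le(2\delta-c_0)\int\psi\kappa^2|A|^2 .
\]
Choose $\delta=c_0/4$ and integrate in time. We have $I(T)\ge0$, and $I(0)\le C\int w^\delta\le C$ by Lemmas \ref{lem:semiconvex} and \ref{lem:ES}. The theorem follows.
\end{proof}

From now on we fix
\[
\beta=\delta/3,\qquad f=w^\beta\big(1+|A|^2+|Y|^2\big).
\]

\begin{thm}\label{thm:L2}
$\displaystyle\int_0^T\!\!\int f\,dt\le C$.
\end{thm}

\begin{proof}
We have $H^2w^\beta=(H^4w^{\delta-2})^{1/3}(|H|w)^{2/3}$ and $H^4\le N^3\kappa^2|A|^2$. By H\"older's inequality, Theorem \ref{thm:monotone} and Lemma \ref{lem:ES},
\[
\int_0^T\!\!\int H^2w^\beta\,dt\le C .
\]
By \eqref{eq:powers},
\[
\beta\int w^\beta\big(|A|^2+(1-\beta)|Y|^2\big)=\frac d{dt}\int w^\beta+\int H^2w^\beta .
\]
Integrate in time and use $0\le\int w^\beta\le C$.
\end{proof}

\section{Partial Regularity and the Brakke Equality}\label{sec:regularity}

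\subsection{The Size of the Singular Set}

We first show that smallness of $\kappa$ in an integral sense forces the Gaussian density to be close to one. This is where higher multiplicity is detected.

\begin{lem}\label{lem:density}
There is $c_1=c_1(n)>0$ with the following property. Let $\Gamma$ be a translate of some $\Gamma^\eps_t$, and suppose that
\[
\int_\Gamma(r\kappa)^\beta\rho_{p_0,2r^2}\,d\cH^N\le c_1
\]
for some $p_0\in\R^{N+1}$ and $r>0$. Then $\int_\Gamma\rho_{p,\tau}\,d\cH^N\le1+\eps_*$ whenever $|p-p_0|\le r$ and $r^2/2\le\tau\le3r^2/2$.
\end{lem}

\begin{proof}
We only use that $\Gamma$ is an entire graph and that $|k(q,q')|\le\kappa(q)$. So we may rescale to $r=1$. Let $L\ge1$ and $0<\vartheta\le1/(10L)$, and set $\cG=\{\kappa\le\vartheta\}$. Since $\rho_{p,\tau}\le C_N\rho_{p_0,2}$,
\[
\int_{\Gamma\setminus\cG}\rho_{p,\tau}\,d\cH^N\le C_Nc_1\vartheta^{-\beta}.
\]

For $q\in\cG$, the open balls of radius $1/\vartheta$ centered at $q\pm\nu(q)/\vartheta$ miss $\Gamma$. One lies above the graph and the other below it. If also $q'\in\cG$, the upper ball at either point is disjoint from the lower ball at the other. Hence
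\[
\big|q-q'\pm\vartheta^{-1}(\nu(q)+\nu(q'))\big|\ge2/\vartheta .
\]
Squaring and adding these inequalities gives $|\nu(q)-\nu(q')|\le\vartheta|q-q'|$.

Let $B$ be a ball of radius at most $L$ which contains a point $q_0\in\cG$. For $q,q'\in\cG\cap B$ we get
\[
|\nu(q)-\nu(q_0)|\le2L\vartheta,\qquad|\langle q-q',\nu(q_0)\rangle|\le3L\vartheta|q-q'| .
\]
So orthogonal projection along $\nu(q_0)$ is injective on $\cG\cap B$, with Jacobian at least $1-2L\vartheta$. Take $B=B_L(p)$ and project to the hyperplane through $p$. This does not increase the distance to $p$, so
\[
\int_{\cG\cap B_L(p)}\rho_{p,\tau}\,d\cH^N\le(1-2L\vartheta)^{-1}.
\]
Taking instead $B$ to be any unit ball gives $\cH^N(\cG\cap B)\le C_N$. Therefore the integral of $\rho_{p,\tau}$ over $\cG\setminus B_L(p)$ is at most $C_Ne^{-L^2/12}$. Now choose $L$ large, then $\vartheta$ small, and then $c_1$ small.
\end{proof}

Call $s\in(-1,1)$ \textbf{two-sided} if it is not the value of $u$ at a local extremum in $\{t>0\}$. Every local extreme value is the supremum or infimum of $u$ over a ball with rational center and radius. So all but countably many $s$ are two-sided. If $s$ is two-sided and $Z^s$ is the track of a smooth flow near a point with $t>0$, then that point is regular, since $u-s$ takes both signs nearby.

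Fix a sequence $\eps_j\to0$. Write points of $\R^{N+1}$ as $(x,z)\in\R^{n+1}\times\R$, and set
\[
\Gamma^{j,s}_t=\Gamma^{\eps_j}_t-(0,s/\eps_j)=\{(x,z):u_{\eps_j}(x,t)=s+\eps_jz\}.
\]

\begin{prop}\label{prop:lower}
Let $s$ be two-sided and let $(x_0,t_0)\in S^s$. For all $z_0\in\R$ and $0<r<\sqrt{t_0/2}$, with $p_0=(x_0,z_0)$,
\[
\liminf_{j\to\infty}\int_{\Gamma^{j,s}_{t_0-r^2}}w^\beta\rho_{p_0,2r^2}\,d\cH^N\ge c\,r^{-\beta}.
\]
\end{prop}

\begin{proof}
By Corollary \ref{cor:noncollapsing}, it suffices to show that the hypothesis of Lemma \ref{lem:density} holds on $\Gamma^{j,s}_{t_0-r^2}$ for only finitely many $j$. Suppose it holds along a subsequence, and let
\[
U=B_r(p_0)\times(t_0-r^2/2,\ t_0+r^2/2).
\]
By Lemma \ref{lem:density} and \eqref{eq:huisken} applied to the constant function, Theorem \ref{thm:white} applies in $U$ with $\tau_0=r^2/2$. So a further subsequence converges in $U$ to a smooth embedded flow.

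We claim that the track of the limit is $\{(x,z,t)\in U:u(x,t)=s\}$, where $u$ is the periodic extension. It is contained in this set because $u_{\eps_j}\to u$ uniformly. Conversely, suppose that $u(x,t)=s$. Every ball about $(x,t)$ contains points with $u>s$ and points with $u<s$. So for any $z$ and all large $j$, the ball contains a point where $u_{\eps_j}=s+\eps_jz$. This proves the claim.

The limit is thus a product with the $z$-axis, and $Z^s$ is the track of a smooth mean curvature flow near $(x_0,t_0)$. This contradicts $(x_0,t_0)\in S^s$.
\end{proof}

\begin{thm}\label{thm:size}
For almost every $s\in(-1,1)$, $\cH^{n-\beta}_P(S^s)<\infty$.
\end{thm}

\begin{proof}
\textbf{Choice of level.}
Define measures $\fm^s_j$ on $\R^{n+1}\times[0,T]$ by
\[
\int\phi\,d\fm^s_j=\int_0^T\!\!\int_{\Gamma^{j,s}_t}\phi(x,t)\,e^{-|x|-|z|}f\,d\cH^N\,dt .
\]
For fixed $z$ we have $\int_\R e^{-|z-s/\eps_j|}\,ds=2\eps_j$. Summing over the periodic translates of $Q$ and using Theorem \ref{thm:L2}, we see that the total masses $|\fm^s_j|$ satisfy
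\[
\int_\R|\fm^s_j|\,ds\le C .
\]
By Fatou's lemma, $\liminf_j|\fm^s_j|<\infty$ for a.e.\ $s$. Fix such an $s$ which is also two-sided. Pass to a subsequence along which the masses are bounded and $\fm^s_j$ converges weakly to a finite measure $\fm$. Since the flow of $M^s$ is initially smooth, $S^s\subset\{t\ge t_*\}$ for some $t_*>0$.

\smallskip\noindent\textbf{A potential estimate.}
Let $X_0=(x_0,t_0)\in S^s$ and $0<r<\sqrt{t_*/2}$. For $z_0\in[0,1]$, put $p_0=(x_0,z_0)$ and $\tau=t_0+r^2-t$. By \eqref{eq:powers}, $\Box(tw^\beta)\le(1+T)f$. Integrating \eqref{eq:huisken} for the function $tw^\beta$ therefore gives
\begin{equation}\label{eq:meanvalue}
\frac{t_*}2\int_{\Gamma^{j,s}_{t_0-r^2}}w^\beta\rho_{p_0,2r^2}\,d\cH^N\le(1+T)\int_0^{t_0-r^2}\!\!\int_{\Gamma^{j,s}_t}f\,\rho_{p_0,\tau}\,d\cH^N\,dt .
\end{equation}
In this range $\max\{r^2,t_0-t\}\le\tau\le T$, and $|p_0|\le R+1$. Splitting the exponential into two equal factors, we have
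\[
\rho_{p_0,\tau}(x,z)\le Ce^{-|x|-|z|}\,\tau^{-N/2}e^{-(|x-x_0|^2+|z-z_0|^2)/8\tau}.
\]
Hence, with $X=(x,t)$,
\[
\int_0^1\rho_{p_0,\tau}(x,z)\,dz_0\le Ce^{-|x|-|z|}\max\{r,d_P(X,X_0)\}^{-n}.
\]
Integrate \eqref{eq:meanvalue} over $z_0\in[0,1]$ and let $j\to\infty$. On the left we use Fatou's lemma and Proposition \ref{prop:lower}. On the right we use that $\max\{r,d_P(\cdot,X_0)\}^{-n}$ is continuous and vanishes at infinity. The result is
\begin{equation}\label{eq:potential}
c\,t_*\,r^{-\beta}\le\int\max\{r,d_P(X,X_0)\}^{-n}\,d\fm(X).
\end{equation}

\smallskip\noindent\textbf{Covering.}
Suppose that $\fm(P_\varrho(X_0))\le\lambda\varrho^{n-\beta}$ for all $\varrho\le\varrho_0$. Summing over dyadic annuli, the right side of \eqref{eq:potential} is at most $C\lambda r^{-\beta}+C\varrho_0^{-n}|\fm|$. Letting $r\to0$ gives $\lambda\ge c\,t_*$. So, for every $X_0\in S^s$,
\[
\limsup_{\varrho\to0}\varrho^{\beta-n}\,\fm(P_\varrho(X_0))\ge c\,t_* .
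\]
Vitali's covering lemma in the metric $d_P$ now gives $\cH^{n-\beta}_P(S^s)\le C|\fm|/t_*$.
\end{proof}

\subsection{Small Singular Sets and the Brakke Equality}

The next proposition is a cutoff argument of a familiar kind; compare \cite{MS,BK,Pay}. It holds in any codimension.

\begin{prop}\label{prop:equality}
Let $\mu_t$ be an integral $n$-dimensional Brakke flow with bounded area ratios. If $\cH^n_P(\sing\mu)=0$, then \eqref{eq:equality} holds for all $0<t_1\le t_2$.
\end{prop}

\begin{proof}
By \eqref{eq:defect}, $\cD$ is a nonnegative distribution on $\{t>0\}$, and hence a Radon measure. It vanishes off the spacetime support and near each fully smooth point. So it is concentrated on $\sing\mu$.

Suppose that $P_{2r}(X)\subset\{t>0\}$. Let $0\le\xi\le1$ be compactly supported in $P_{2r}(X)$, with $\xi=1$ on $P_r(X)$ and $|\partial_t\xi|+|D\xi|^2\le Cr^{-2}$. Since $2\xi D\xi\cdot\vec H-\xi^2|\vec H|^2\le|D\xi|^2$,
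\[
\cD(P_r(X))\le\cD(\xi^2)\le\iint2|\partial_t\xi|+|D\xi|^2\,d\mu_t\,dt\le C\Lambda r^n .
\]
Thus $\cD$ vanishes on $\cH^n_P$-null sets, and $\cD=0$.

Now test with products $\phi(x)\chi(t)$. We find that $t\mapsto\mu_t(\phi)$ agrees a.e.\ with a locally absolutely continuous function whose derivative is $\cB(\mu_t,\phi)$. By \eqref{eq:sandwich}, the two functions agree at every $t>0$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}

Let $s$ be two-sided and satisfy the conclusion of Theorem \ref{thm:size}. For each $t$, the set $F_t(M^s)$ is the union of a smooth hypersurface and a slice of $S^s$, and that slice has $\cH^n$ measure zero. So the level set flow is nonfattening, and Theorem \ref{thm:ilmanen} provides the Brakke flow $\mu_t$.

The reduced boundary of $\{u(\cdot,t)>s\}$ is contained in $F_t(M^s)$, and the two sets coincide near each regular point. Therefore $\mu_t=\cH^n\lfloor F_t(M^s)$ for every $t$, and $\sing\mu\subset S^s$. This proves (2).

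At a fully smooth point, the only tangent flow is a static plane of multiplicity one. So the set in (1) is contained in $\sing\mu$, and (1) follows.

By (2), $\cH^n_P(\sing\mu)=0$. Proposition \ref{prop:equality} gives (3) for $t_1>0$. The flow is smooth for a short time, so (3) also holds for $t_1=0$. \qed

\subsection{Proof of Corollary \ref{cor:conj}}

At small scales the Euclidean distance in spacetime is at most $2d_P$, and the two distances agree on each time slice. So parts (1) and (2) of Theorem \ref{thm:main} imply Conjecture \ref{cj:A}, (P1) and (P2). Part (3) is Conjecture \ref{cj:D}. It implies (P3), and taking $\phi=1$ on $B_R$ gives Conjecture \ref{cj:B}.

For Conjecture \ref{cj:C}, let $b(t)=\int1+|\vec H|^2\,d\mu_t$, which is integrable. Choose a countable set of test functions $\phi_i$ which is dense in $C^2_c(\R^{n+1},\R_{\ge0})$ for the $C^1(B_R)$ seminorm. Almost every $t$ is a Lebesgue point of $b$ and of all the functions $\cB(\mu_t,\phi_i)$. Since
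\[
|\cB(\mu_t,\phi)-\cB(\mu_t,\phi_i)|\le2\|\phi-\phi_i\|_{C^1(B_R)}\,b(t),
\]
such a $t$ is a Lebesgue point of $\cB(\mu_t,\phi)$ for every $\phi$. By \eqref{eq:equality}, the derivative of $\mu_t(\phi)$ exists at $t$ and equals $\cB(\mu_t,\phi)$.

Finally, cover $\sing\mu$ by balls $P_{r_i}(x_i,t_i)$ with $\sup_ir_i$ arbitrarily small and $\sum_ir_i^{n-\beta}$ bounded. If $n\le2$, then $\sum_ir_i^2\to0$, so the singular times have measure zero. If $n\ge3$, then
\[
\int\sum_{i:\,|t-t_i|<r_i^2}r_i^{n-2-\beta}\,dt\le2\sum_ir_i^{n-\beta},
\]
and Fatou's lemma gives $\cH^{n-2-\beta}((\sing\mu)_t)<\infty$ for a.e.\ $t$. \qed

\end{document}
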